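\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}

\title[Orbit graphs and intersection cohomology]{Orbit graphs and the combinatorial invariance of intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a combinatorial invariance theorem for actions of solvable groups. Let a connected solvable group act on a complex variety with finitely many orbits and connected stabilizers. Suppose that every orbit has an attractive slice containing finitely many invariant curves, with pairwise independent weights. These curves form a directed graph on the set of orbits. We show that the local intersection cohomology of the orbit closures depends only on this graph and on finite combinatorial data attached to its faces of rank two. If the faces are rationally smooth, the graph and the list of its faces suffice. The theorem contains both the combinatorial invariance of the intersection cohomology of toric varieties and that of the Kazhdan--Lusztig polynomials of Kac--Moody groups. It also applies to partial flag varieties and to affine horospherical varieties.
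\end{abstract}

\maketitle

\section{Introduction}

Let a group act on a complex variety with finitely many orbits. To a pair of orbits $u\subseteq\overline v$ one attaches the Poincar\'e polynomial $P_{u,v}(q)$ of the local intersection cohomology of $\overline v$ along $u$. For a Borel subgroup acting on a flag variety, these are the Kazhdan--Lusztig polynomials \cite{KL,KL2}. For a partial flag variety, they are the parabolic polynomials of Deodhar \cite{Deo,KT}. For a torus acting on a toric variety, they are the $g$-polynomials of Stanley \cite{Sta,Fie}.

The $g$-polynomials depend only on the poset of orbits. Lusztig and Dyer conjectured that the same is true of the Kazhdan--Lusztig polynomials. Their conjecture was proved for lower intervals in \cite{BCM}, and has recently been proved in general by OpenAI \cite{OAI}; a second proof is given in \cite{GGZZ}.

\begin{thm}[\cite{OAI}]
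\label{cic}
Isomorphic Bruhat intervals have the same Kazhdan--Lusztig polynomial.
\end{thm}

Marietti \cite{Mar1,Mar2} proposed a parabolic version of this statement and proved it for lower intervals. Barkley and Gaetz \cite{BG} showed that it is equivalent to Theorem~\ref{cic}. The input of the parabolic version is an interval in the whole Coxeter group, because the poset of orbits of a partial flag variety does not determine its intersection cohomology. This was observed by Mongelli (see \cite{Mar1}, and Example~\ref{example} below).

These facts lead to two questions. Which varieties have combinatorially invariant intersection cohomology? And which combinatorial structure, intrinsic to the variety, should replace the poset? Braden and MacPherson \cite{BM} compute intersection cohomology from the graph of invariant curves, for varieties stratified by affine spaces. Their algorithm is linear algebra with the weights of the curves, so it does not say that the weights can be forgotten. The proofs of Theorem~\ref{cic}, on the other hand, rest on reflection orders and dihedral subgroups.

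In this work, we answer both questions for a class of varieties which is defined without reference to Coxeter groups. Let $X$ be a variety on which a connected solvable group acts with finitely many orbits and connected stabilizers. We call $X$ \emph{admissible} if each orbit $x$ has a slice which is contracted by a torus $T_x$ and contains finitely many $T_x$-stable curves, with pairwise independent weights. The torus $T_x$ may vary with $x$, and the orbits need not contain fixed points.

A curve in the slice at $x$ whose general point lies in $y$ is an edge $x\to y$ of the \emph{orbit graph} of $X$. Two edges leaving $x$ span a \emph{face}, which is the subgraph cut out by a subtorus of codimension two in $T_x$. We call a face \emph{smooth} if the orbit closures in the fixed locus of this subtorus are rationally smooth near $x$. Each edge leaving $x$ has two \emph{sides} in the face; a side consists of two sets of edges and a nonnegative integer (Definition~\ref{faces}).

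We first give a method for computing the polynomials $P_{x,w}$. A generic cocharacter of $T_x$ is negative on a set $F$ of edges leaving $x$, which we call a \emph{chamber}. We attach to it a polynomial $P^F_{x,w}$. If two chambers differ by an edge $e\colon x\to y$, then
\begin{equation}
\label{recursion}
P^{F\cup\{e\}}_{x,w}(q)=P^{F}_{x,w}(q)+(q-1)\,q^{j}\,P^{G}_{y,w}(q),
\end{equation}
for an explicit chamber $G$ at $y$ and an explicit integer $j$. This recursion determines all the polynomials $P_{x,w}$. It is the analogue of Dyer's formula in terms of reflection orders \cite{Dy2}, and of the computation of toric $h$-vectors by sweeping a polytope \cite{Lee}.

The chambers depend on the weights. Our main result says that the outcome of the recursion does not (Theorem~\ref{main}).

\begin{thm*}
Let $u\le v$ and $u'\le v'$ be orbits in two admissible varieties, for possibly different groups. Let $\psi$ be an isomorphism between the orbit graphs of $[u,v]$ and $[u',v']$ which matches the faces. Suppose that, for each pair of corresponding faces, either both are smooth or $\psi$ matches their sides. Then
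$$P_{x,w}(q)=P_{\psi(x),\psi(w)}(q)\qquad\text{for all }x,w\in[u,v].$$
\end{thm*}

For toric varieties and for flag varieties, all faces are smooth and the poset determines the graph and its faces. Hence the invariance of the $g$-polynomials and Theorem~\ref{cic}, for Weyl groups of Kac--Moody groups, are two cases of one theorem. In Section~\ref{last} we deduce both, and we treat partial flag varieties and horospherical varieties as well.

The plan of the final comparison comes from \cite{OAI}: one transports an order of the edges from one graph to the other, bounds a Hilbert series one edge at a time, and obtains equality by exchanging the two graphs. The modules we use are modeled on those of \cite{BM}. What we add is a wall-crossing theorem for arbitrary admissible varieties, based on hyperbolic localization \cite{Bra}. It takes the place of reflection orders and of Soergel bimodules, and it allows faces with arbitrary singularities.

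The theorem has limits. Being geometric, it does not cover the noncrystallographic groups in Theorem~\ref{cic}, and it says nothing about Hecke algebras with unequal parameters. We also leave the following question open.

\begin{que}
Can the condition on the sides of the singular faces be dropped?
\end{que}

\section{Notation, definitions and preliminaries}

All varieties are complex and reduced, and may be reducible. Cohomology has rational coefficients. A cocharacter may be rational; when we let it act, we replace it by a positive integral multiple. We follow \cite{BL} for equivariant sheaves.

\subsection{Admissible varieties}
Let $B$ be a connected solvable linear algebraic group with maximal torus $T$. Let $X$ be a $B$-variety which has finitely many orbits and is covered by $T$-stable affine open sets. For orbits $x$ and $y$, we write $x\le y$ if $x\subseteq\overline y$.

\begin{defi}
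We say that $X$ is \emph{admissible} if, for each orbit $x$, we are given a point $p_x\in x$ and a locally closed affine subvariety $N_x$ such that:
\begin{enumerate}
\item[A1.] the stabilizer $B_{p_x}$ is connected, and $T_x=T\cap B_{p_x}$ is a maximal torus of it;
\item[A2.] $N_x$ is $T_x$-stable, $N_x\cap x=\{p_x\}$, the action map $B\times N_x\to X$ is smooth, and a cocharacter $\eta_x$ of $T_x$ contracts $N_x$ to $p_x$;
\item[A3.] $N_x$ contains finitely many closed irreducible $T_x$-stable curves, and their weights are pairwise nonproportional.
\end{enumerate}
\end{defi}

Condition A2 says that $N_x$ is an attractive slice, as in \cite{Bri}. A curve as in A3 is the union of $p_x$ and of one $T_x$-orbit. Its \emph{weight} is the character $\alpha$ of $T_x$ whose kernel is the stabilizer of this orbit and which satisfies $\alpha(\eta_x)>0$. A closed $B$-stable subvariety of $X$ is again admissible.

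\subsection{The orbit graph and its faces}
The \emph{orbit graph} $\Gamma$ has the orbits as its vertices. It has an edge $e\colon x\to y$ for each curve $C_e\subseteq N_x$ as in A3 such that $C_e^\circ=C_e\setminus\{p_x\}$ lies in $y$. Multiple edges are allowed. We write $E_x$ for the set of edges leaving $x$.

For an edge $e\colon x\to y$, we let $t(e)=y$, we denote the weight of $C_e$ by $\alpha_e$, and we let $T_e$ be the identity component of $\ker\alpha_e$. We fix a point $p_e\in C_e^\circ$. By A2, the variety $N_x\cap y$ is smooth. Its tangent space at $p_e$ is a representation $V_e$ of $T_e$.

For a subtorus $K\subseteq T$, let $B^K$ be its centralizer. Let $\Gamma^K$ be the graph formed by the vertices $z$ with $K\subseteq T_z$ and the edges $f$ with $K\subseteq T_f$.

\begin{lem}
\label{basic}
\begin{enumerate}
\item Let $Z$ be a nonempty closed $T_x$-stable subset of $N_x$. If $Z$ contains none of the curves $C_e$, then $Z=\{p_x\}$. If it contains exactly one, then $Z$ is that curve.
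\item The fixed locus $X^K$ is an admissible $B^K$-variety. Its orbits are the sets $z^K$ with $K\subseteq T_z$, and its orbit graph is $\Gamma^K$. We have $z^K\subseteq\overline{w^K}$ if and only if $\Gamma^K$ contains a directed path from $z$ to $w$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The quotient of $Z\setminus\{p_x\}$ by $\eta_x$ is a projective variety, whose $T_x$-fixed points are the curves $C_e$ contained in $Z$. A torus acting on an irreducible projective variety has a fixed point, and has at least two if the dimension is positive.

(2) Suppose that $K$ fixes $bp_z$. Then $b^{-1}Kb$ is a torus in $B_{p_z}$. After multiplying $b$ on the right by an element of $B_{p_z}$, we may assume $b^{-1}Kb\subseteq T_z$. Conjugation acts trivially on $B/R_u(B)\cong T$, so $b\in B^K$ and $K\subseteq T_z$. This describes the orbits.

The centralizer of a torus in a connected group is connected, and a smooth $K$-equivariant map induces a smooth map of fixed loci. Hence $X^K$ is admissible, with slices $N_z^K$ and orbit graph $\Gamma^K$.

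A directed path clearly gives a closure relation. Conversely, let $z^K\subseteq\overline{w^K}$ and $z\ne w$. The set $B^KN_z^K$ is open in $X^K$, so $N_z^K$ meets $w^K$. By (1), $N_z^K\cap\overline{w^K}$ contains a curve $C_f$. Then $t(f)^K\subseteq\overline{w^K}$, and we conclude by descending induction on $z$.
\end{proof}

In particular, for each edge $e\colon x\to y$, we have $T_e\subseteq T_y$, and we can fix $b_e\in B^{T_e}$ such that $b_ep_e=p_y$.

\begin{defi}
\label{faces}
Let $K$ be a subtorus of codimension two in $T_x$ such that at least two edges of $E_x$ lie in $\Gamma^K$. The part $\Phi$ of $\Gamma^K$ which can be reached from $x$ by directed paths is a \emph{face based at $x$}. We denote its reachability order by $\le_\Phi$. We say that $\Phi$ is \emph{smooth} if $\overline{w^K}$ is rationally smooth along $z^K$ whenever $z\le_\Phi w$.

Let $e\colon x\to y$ be an edge of $\Phi$. Choose a nonzero character $\pi_\Phi$ of $T_e$ which is trivial on $K$. Let $F$ (respectively, $G$) be the set of edges $f$ of $\Phi$ leaving $x$ (respectively, $y$) such that $\alpha_f|_{T_e}$ is a negative multiple of $\pi_\Phi$. Let $j$ be the number of weights of $V_e$ which are negative multiples of $\pi_\Phi$, counted with multiplicity. The triple $(F,G,j)$ and the triple obtained in the same way from $-\pi_\Phi$ are the \emph{sides} of $e$ in $\Phi$.
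\end{defi}

By A3, two distinct edges of $E_x$ lie in exactly one face based at $x$.

\begin{lem}
\label{transverse}
Let $e\colon x\to y$ be an edge. Let $\chi$ be a nonzero weight of $V_e$, or the restriction to $T_e$ of $\alpha_f$ for some $f\in(E_x\setminus\{e\})\cup E_y$. Then $\chi$ is a nonzero multiple of $\pi_\Phi$ for exactly one face $\Phi$ based at $x$ and containing $e$.
\end{lem}
\begin{proof}
For $f\in E_x\setminus\{e\}$, this follows from A3. In the other cases, let $K\subseteq T_e$ be the identity component of $\ker\chi$. We claim that $N_x^K\ne C_e$. If $\chi$ is a nonzero weight of $V_e$, then $\dim V_e^K\ge2$, so $\dim N_x^K\ge2$. If $f\in E_y$, then $e$ and $f$ lie in $\Gamma^K$, so $t(f)^K$ meets the open set $B^KN_x^K$, and $N_x^K$ meets $t(f)$.

By Lemma~\ref{basic}, $N_x^K$ contains a second curve. Thus $K\ne T_e$ by A3, and $K$ defines the required face.
\end{proof}

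\subsection{Equivariant cohomology}
For a torus $K$, the ring $H^*_K(\mathrm{pt})$ is the ring of polynomials on its Lie algebra, with characters in degree two. We denote this ring by $A$, $A_x$, $A_e$ for $K=T$, $T_x$, $T_e$. Thus $A_e=A_x/(\alpha_e)$, and all these rings are quotients of $A$. The \emph{graded rank} of a graded free module is $\sum q^{i/2}$, where $i$ runs over the degrees of a homogeneous basis.

Let $Y$ be an affine $K$-variety, $\G$ a constructible equivariant complex on $Y$, and $\xi$ a cocharacter of $K$. We denote the fixed locus of $\xi$ by $Y^\xi$. We let $i\colon Y_\xi\to Y$ be the inclusion of the closed set of points $z$ such that $\lim_{t\to0}\xi(t)z$ exists. The \emph{hyperbolic restriction} of $\G$ is $(i^!\G)|_{Y^\xi}$. It maps naturally to $\G|_{Y^\xi}$. It is also defined for varieties covered by $K$-stable affine open sets, and it is equivariant for any group which acts on $(Y,\G)$ and commutes with $\xi$. We use three known facts.

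\begin{enumerate}
\item[F1.] (Contraction; see \cite{Bra}.) The direct image of an equivariant complex under the limit map $Y_\xi\to Y^\xi$ is its restriction to $Y^\xi$.
\item[F2.] (Localization; see \cite{GKM}.) Let $\q$ be a prime ideal of $H^*_K(\mathrm{pt})$. After localization at $\q$, the module $H^*_K(Y,\G)$ does not change if we replace $Y$ by the set of points whose stabilizer has a Lie algebra containing the zero set of $\q$. Here $Y$ need not be affine.
\item[F3.] (Purity; \cite{Bra}.) The hyperbolic restriction of a pure complex is pure.
\end{enumerate}

We also use two standard consequences of purity. First, the $K$-equivariant cohomology of a pure complex on a point is free, has the Poincar\'e polynomial of the complex as its graded rank, and passes to subtori by extension of scalars. Second, on a variety with finitely many orbits and connected stabilizers, a pure equivariant complex is a direct sum of shifts of intersection complexes of orbit closures.

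\subsection{Intersection cohomology polynomials}
Let $\IC(\overline w)$ be the intersection complex of $\overline w$, normalized to be $\mathbb Q$ in degree zero on $w$ and extended by zero to $X$. We set
$$P_{x,w}(q)=\sum_i\dim\mathcal H^i_{p_x}(\IC(\overline w))\,q^{i/2}.$$
This is a polynomial in $q^{1/2}$; we shall not need the vanishing of odd cohomology. If $x<w$ and $c=\dim w-\dim x$, then
\begin{equation}
\label{degree}
P_{x,w}(0)\neq0\qquad\text{and}\qquad\deg P_{x,w}<c/2.
\end{equation}
By A2, the restriction of $\IC(\overline w)$ to $N_x$ is the intersection complex of $N_x\cap\overline w$. It is therefore pure, and by duality its costalk at $p_x$ has Poincar\'e polynomial $q^cP_{x,w}(q^{-1})$.

\section{Chambers and wall crossing}
\label{walls}

In this section, we prove (\ref{recursion}) at the level of modules and then localize it at a face. These results are needed in Section~\ref{transport}. We fix an admissible variety $X$ and an orbit $w$, and we let $\F=\IC(\overline w)$.

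\subsection{The module of a chamber}
For a vertex $x$ and an edge $e\colon x\to y$, set
$$M_x=H^*_{T_x}(\F_{p_x}),\qquad M_e=H^*_{T_e}(\F_{p_y}).$$
By F1, we have $M_x=H^*_{T_x}(N_x,\F)$. By F3, applied to $\eta_x$, the module $M_x$ is free of graded rank $P_{x,w}$. Likewise, $M_e=M_y\otimes_{A_y}A_e$.

The element $b_e$ identifies $H^*_{T_e}(\F_{p_e})$ with $M_e$. The finite group $\ker\alpha_e/T_e$ acts trivially on this module. Indeed, $\ker\alpha_e$ lies in the connected group $B_{p_e}$, so it acts trivially on $\mathcal H^*_{p_e}(\F)$. Hence $H^*_{T_x}(C_e^\circ,\F)=M_e$, and restriction from $N_x$ to $C_e^\circ$ defines a map
$$\rho_e\colon M_x\longrightarrow M_e.$$
For arbitrary subsets $F\subseteq E_x$ and $G\subseteq E_y$, we define
$$M_x(F)=\bigcap_{f\in F}\ker\rho_f,\qquad M_e(G)=\text{the image of }M_y(G)\text{ in }M_e.$$

\begin{lem}
\label{edgefree}
If $M_y(G)$ is free over $A_y$, then $M_e(G)$ is free over $A_e$, with the same graded rank. The quotient $M_e/M_e(G)$ is killed by $\prod_{f\in G}\alpha_f$.
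\end{lem}
\begin{proof}
The product kills $M_y/M_y(G)$, and is nonzero in $A_e$ by Lemma~\ref{transverse}. So the map $M_y(G)\otimes_{A_y}A_e\to M_e$, between free modules of the same rank, has torsion cokernel. It is therefore injective.
\end{proof}

A \emph{chamber at $x$} is a set of the form
$$F_\xi=\{f\in E_x:\alpha_f(\xi)<0\},$$
where $\xi$ is a cocharacter of $T_x$ such that $\alpha_f(\xi)\ne0$ for all $f\in E_x$. The cocharacters $\eta_x$ and $-\eta_x$ give the chambers $\emptyset$ and $E_x$.

\begin{pro}
\label{free}
Let $F_\xi$ be a chamber at $x$. The $T_x$-equivariant cohomology of $\F|_{N_x}$ with supports in $(N_x)_\xi$ is free, and it maps isomorphically onto $M_x(F_\xi)$.
\end{pro}
\begin{proof}
Call this cohomology $L$. By Lemma~\ref{basic}, $p_x$ is the only point of $N_x$ fixed by $\xi$. By F1, $L$ is the equivariant cohomology of the hyperbolic restriction of $\F|_{N_x}$. It is free by F3.

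Let $U=N_x\setminus(N_x)_\xi$. The set $U$ contains no fixed point, and its one-dimensional orbits are the $C_f^\circ$ with $f\in F_\xi$. By F2, the module $H^*_{T_x}(U,\F)$ is torsion. The long exact sequence then identifies $L$ with the kernel of $M_x\to H^*_{T_x}(U,\F)$. In particular, $L\subseteq M_x(F_\xi)$.

By F2 again, the restriction $H^*_{T_x}(U,\F)\to\bigoplus_{f\in F_\xi}M_f$ is an isomorphism at each prime of height one. So $L$ and $M_x(F_\xi)$ agree at these primes. A free module over a polynomial ring is the intersection of its localizations at the primes of height one. Hence $L=M_x(F_\xi)$.
\end{proof}

For a chamber $F$ at $x$, we let $P^F_{x,w}$ be the graded rank of $M_x(F)$. For $x\le w$, we have
\begin{equation}
\label{ends}
P^{\emptyset}_{x,w}(q)=P_{x,w}(q),\qquad P^{E_x}_{x,w}(q)=q^{\dim w-\dim x}P_{x,w}(q^{-1}).
\end{equation}

\subsection{Crossing an edge}
Let $K$, $Y$, $\G$, $\xi$ and $i$ be as in the definition of hyperbolic restriction, and let $p\in Y^K$. We denote by $I(Y,p)$ the image of the map $H^*_K((i^!\G)_p)\to H^*_K(\G_p)$. For a representation $V$ of $K$, we denote by $\eu_\xi(V)$ the product of the weights of $V$ which are negative on $\xi$, taken with multiplicity.

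\begin{lem}
\label{smoothmap}
Let $\phi\colon Z\to Y$ be a smooth equivariant map of affine $K$-varieties. Let $z\in Z^K$, and let $V$ be the tangent space of the fiber of $\phi$ at $z$. Then, for the complexes $\phi^*\G$ and $\G$,
$$I(Z,z)=\eu_\xi(V)\,I(Y,\phi(z)).$$
\end{lem}
\begin{proof}
Lift a basis of weight vectors of $V^*$ to weight vectors in the ideal of $z$. This gives an equivariant map $Z\to Y\times V$ which is \'etale at $z$. In the completed local ring at a fixed point, the set $Z_\xi$ is cut out by the functions $h$ such that $h(\xi(t)\,\cdot\,)=t^nh$ for some $n<0$, and similarly for $Y\times V$. Hence the \'etale map identifies the germ of $Z_\xi$ with the germ of $Y_\xi\times V_\xi$.

We may thus assume that $Z=Y\times V$. The assertion follows from the Thom isomorphism for $V_\xi\subseteq V$, since the Euler class of $V/V_\xi$ is $\eu_\xi(V)$.
\end{proof}

Let $e\colon x\to y$ be an edge. A cocharacter $\xi$ of $T_e$ is \emph{regular} if it is nonzero on all the characters $\chi$ of Lemma~\ref{transverse}. The \emph{crossing} of $e$ defined by a regular cocharacter $\xi$ is the triple $(F,G,j)$, where
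$$F=\{f\in E_x:\alpha_f(\xi)<0\},\qquad G=\{f\in E_y:\alpha_f(\xi)<0\},$$
and $j$ is the number of factors of $\eu_\xi(V_e)$. Clearly, $G$ is a chamber at $y$. For large $n$, the cocharacters $\xi_\pm=n\xi\pm\eta_x$ show that $F=F_{\xi_+}$ and $F\cup\{e\}=F_{\xi_-}$ are chambers at $x$.

In each face $\Phi$ based at $x$ and containing $e$, the cocharacter $\xi$ selects a side $(F\cap\Phi,G\cap\Phi,j_\Phi)$, and $-\xi$ selects the other side. By Lemma~\ref{transverse},
\begin{equation}
\label{jsum}
j=\sum_\Phi j_\Phi .
\end{equation}

\begin{thm}
\label{crossing}
Let $(F,G,j)$ be the crossing of $e\colon x\to y$ defined by $\xi$. Then
$$\rho_e(M_x(F))=\eu_\xi(V_e)\,M_e(G).$$
Consequently, formula \eqref{recursion} holds.
\end{thm}
\begin{proof}
Write $N=N_x$. By Lemma~\ref{basic}, $N^\xi=C_e$. Embed $N$ in a representation of $T_x$ whose weights are positive on $\eta_x$. For large $n$, we see that $N_{\xi_+}=N_\xi$, and that $N_{\xi_-}$ is the fiber over $p_x$ of the limit map $N_\xi\to C_e$.

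Let $i\colon N_\xi\to N$ be the inclusion, and let $Q=H^*_{T_x}(N_\xi\setminus N_{\xi_-},i^!\F)$. By F1,
$$Q=H^*_{T_x}(C_e^\circ,i^!\F)=H^*_{T_e}((i^!\F)_{p_e})^{\ker\alpha_e/T_e}.$$
By Proposition~\ref{free}, the long exact sequence for the supports $N_{\xi_-}\subseteq N_{\xi_+}$ has terms $M_x(F\cup\{e\})$, $M_x(F)$ and $Q$. The first is free and the last is torsion, so the connecting map vanishes and $M_x(F)\to Q$ is onto. Thus $\rho_e(M_x(F))$ is the image of $Q$ in $M_e$. Since the finite group $\ker\alpha_e/T_e$ acts trivially on $M_e$, we obtain
$$\rho_e(M_x(F))=I(N_x,p_e).$$
Here and below, $I$ refers to the torus $T_e$ and the cocharacter $\xi$.

We now compare the slices at $x$ and at $y$. Consider the affine variety
$$Z=\{(g,z)\in B\times N_x: gz\in N_y\}.$$
The torus $T_e$ acts on it, by conjugation on the first factor, and fixes $(b_e,p_e)$. The maps $(g,z)\mapsto z$ and $(g,z)\mapsto gz$ are base changes of the action maps of $N_y$ and of $N_x$, so they are smooth. The pullbacks of $\F$ under these two maps are identified by equivariance.

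The fiber of the first map over $p_e$ is $B_{p_y}b_e$. The fiber of the second over $p_y$ is a principal $B_{p_y}$-bundle over $N_x\cap y$. So the tangent spaces of these fibers are $V$ and $V\oplus V_e$, where $V$ is the Lie algebra of $B_{p_y}$. By Lemma~\ref{smoothmap},
$$\eu_\xi(V)\,I(N_x,p_e)=\eu_\xi(V)\,\eu_\xi(V_e)\,I(N_y,p_y).$$
We can cancel $\eu_\xi(V)$ because $M_e$ is free. Finally, $I(N_y,p_y)=M_e(G)$, by Proposition~\ref{free} at $y$ and extension of scalars from $A_y$ to $A_e$. This proves the first assertion.

The kernel of $\rho_e$ on $M_x(F)$ is $M_x(F\cup\{e\})$. By Lemma~\ref{edgefree}, its image is free over $A_x/(\alpha_e)$, of graded rank $q^jP^G_{y,w}$. Taking Hilbert series gives \eqref{recursion}.
\end{proof}

\begin{lem}
\label{gallery}
Every chamber at $x$ belongs to a sequence of chambers $\emptyset=F_0\subset F_1\subset\dots\subset F_m=E_x$ such that, for each $k$, we have $F_k=F_{k-1}\cup\{e_k\}$ and the edge $e_k$ has a crossing of the form $(F_{k-1},G_k,j_k)$.
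\end{lem}
\begin{proof}
Let the chamber be $F_\xi$, and set $\tau_e=\alpha_e(\xi)/\alpha_e(\eta_x)$. The map $\xi\mapsto\xi-\tau_e\eta_x$ is a linear projection onto the cocharacters of $T_e$. After a small perturbation of $\xi$, all these projections are regular. The numbers $\tau_e$ are then distinct, and we list the edges by increasing $\tau_e$.
\end{proof}

It follows that \eqref{recursion} computes all the polynomials $P^F_{x,w}$, by descending induction on $x$. Indeed, summing it along such a sequence gives $P^{E_x}_{x,w}-P^\emptyset_{x,w}$, which determines $P_{x,w}$ by \eqref{degree} and \eqref{ends}.

\subsection{Localization at a face}
Let $\Phi$ be a face based at $x$, with torus $K$, and let $e\colon x\to y$ be an edge of $\Phi$. Let $\p$ be the kernel of $A\to H^*_K(\mathrm{pt})$. Its image in $A_e$ is $(\pi_\Phi)$. For a set of edges $F$ and a vertex $z$ of $\Phi$, we write
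$$F[z]=\{f\in F\cap\Phi: t(f)\le_\Phi z\}.$$
Let $F\subseteq E_x\setminus\{e\}$, $G\subseteq E_y$ and $j\ge0$. We call $(F,G,j)$ \emph{balanced on $\Phi$} if
$$|F[z]|=j+|G[z]|\qquad\text{for all }z\ge_\Phi y.$$
This condition involves only the graph $\Phi$.

\begin{pro}
\label{local}
\begin{enumerate}
\item If $\Phi$ is smooth, the sides of $e$ in $\Phi$ are balanced on $\Phi$.
\item Suppose either that $(F\cap\Phi,G\cap\Phi,j)$ is a side of $e$ in $\Phi$, or that $\Phi$ is smooth and $(F,G,j)$ is balanced on $\Phi$. Then
$$\rho_e(M_x(F))_\p=\pi_\Phi^{\,j}\,M_e(G)_\p .$$
\end{enumerate}
\end{pro}
\begin{proof}
We begin with a computation. Suppose that $\Phi$ is smooth, and let $z$ be a vertex of $\Phi$. Denote by $M^z$ the modules attached to the admissible variety $X^K$ and the complex $\IC(\overline{z^K})$. On the open subset of $X^K$ formed by the orbits in $\Phi$, this complex is the constant sheaf on $\overline{z^K}$.

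If $z\not\ge_\Phi y$, then $M^z_e=0$. Let $z\ge_\Phi y$. Then $M^z_x=A_x$ and $M^z_y=A_y$. For an edge $f$ of $\Phi$ leaving $x$ or $y$, the map $\rho_f$ is reduction modulo $\alpha_f$ if $t(f)\le_\Phi z$, and is zero otherwise. By A3, the ideals $M^z_x(F\cap\Phi)$ and $M^z_y(G\cap\Phi)$ are generated by the products of the $\alpha_f$ over $F[z]$ and over $G[z]$. Each of these factors restricts to a nonzero multiple of $\pi_\Phi$, by Lemma~\ref{transverse}. Hence
\begin{equation}
\label{rankone}
\rho_e(M^z_x(F\cap\Phi))=\pi_\Phi^{|F[z]|}A_e,\qquad M^z_e(G\cap\Phi)=\pi_\Phi^{|G[z]|}A_e.
\end{equation}

(1) A side of $e$ in $\Phi$ is a crossing of $e$ in the variety $X^K$. Apply Theorem~\ref{crossing} to $X^K$ and $\IC(\overline{z^K})$, and compare with \eqref{rankone}.

(2) If $f\in E_x\cup E_y$ is not in $\Phi$, then $\alpha_f$ is nontrivial on $K$, and so $(M_f)_\p=0$. Thus both members of the assertion depend only on $F\cap\Phi$, $G\cap\Phi$ and $j$.

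In the first case, choose a regular cocharacter $\xi$ which selects the given side, and localize Theorem~\ref{crossing} at $\p$. The element $\eu_\xi(V_e)$ becomes a unit times $\pi_\Phi^{\,j}$.

In the second case, choose a cocharacter of $K$ whose fixed locus in $X$ is $X^K$. By F3, the corresponding hyperbolic restriction $\G$ of $\F$ is a direct sum of shifts of complexes $\IC(\overline{z^K})$, equivariantly for $B^K$. The summands with $z\notin\Phi$ vanish on all the orbits in $\Phi$.

Let $p\in X^K$, and let $K'\subseteq T$ be a torus which contains $K$ and fixes $p$. The cone of $\G_p\to\F_p$ is the cohomology of $\F$ on a small neighborhood of $p$ with the attracting set removed. This space has no $K$-fixed points. By F2, for the maximal compact subgroup of $K'$, the map $H^*_{K'}(\G_p)\to H^*_{K'}(\F_p)$ is an isomorphism at $\p$.

For $f$ in $\Phi$, we have $C_f\subseteq X^K$ and $b_f\in B^K$. So these isomorphisms commute with the maps $\rho_f$ and with $M_y\to M_e$. Therefore, at $\p$, the modules $M_x$, $M_y$, $M_f$ and the maps between them are direct sums of shifts of those for the $M^z$, with $z\in\Phi$. On each summand, the assertion follows from \eqref{rankone} and the balance condition.
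\end{proof}

\section{Intersection cohomology and transported chambers}
\label{transport}

In this section, we show that the chambers of one admissible variety may be used in \eqref{recursion} to compute the intersection cohomology of another.

Let $u\le v$ be orbits of an admissible variety. By the \emph{orbit graph of $[u,v]$} we mean the part of the orbit graph of $\overline v$ on the vertices $x\ge u$. Its faces are the faces of $\overline v$ based at these vertices.

\begin{defi}
An isomorphism $\psi$ between the orbit graphs of $[u,v]$ and $[u',v']$ is a \emph{combinatorial equivalence} if the following conditions hold for all $x\in[u,v]$:
\begin{enumerate}
\item $\psi$ induces a bijection from the faces based at $x$ to the faces based at $\psi(x)$;
\item for each face $\Phi$ based at $x$, either $\Phi$ and $\psi(\Phi)$ are both smooth, or $\psi$ maps the sides of $e$ in $\Phi$ onto the sides of $\psi(e)$ in $\psi(\Phi)$ for all $e\in E_x\cap\Phi$.
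\end{enumerate}
\end{defi}

Here $\psi$ sends $(F,G,j)$ to $(\psi(F),\psi(G),j)$. The inverse of a combinatorial equivalence is a combinatorial equivalence. No relation is assumed between the two groups, the ranks of the tori, or the dimensions of the orbits.

\begin{thm}
\label{main}
Let $u\le v$ and $u'\le v'$ be orbits in admissible varieties $X$ and $X'$. If $\psi$ is a combinatorial equivalence from $[u,v]$ to $[u',v']$, then
$$P_{x,w}(q)=P_{\psi(x),\psi(w)}(q)\qquad\text{for all }x,w\in[u,v].$$
\end{thm}
\begin{proof}
We may assume that $X=\overline v$ and $X'=\overline{v'}$. We identify the two graphs by $\psi$, and we mark the objects attached to $X'$ with a prime. Fix $w$. We prove the following statement by descending induction on $x\in[u,v]$.

\smallskip
\noindent$(*)$ \emph{If $F$ is a chamber at $x$ for $X$ or for $X'$, then $M_x(F)$ and $M'_x(F)$ are free and have the same graded rank.}
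\smallskip

The theorem is the case $F=\emptyset$. If $x\not\le w$, both modules are zero. If $x=w$, both are free of graded rank $1$. So let $x<w$.

For a finitely generated graded $A_x$-module $L$ and a real number $0<q<1$, put
$$[L]=(1-q)^{\dim T_x}\sum_i\dim L^i\,q^{i/2}.$$
This quantity is additive in exact sequences and positive for $L\ne0$. If $L$ is free, it is the graded rank of $L$. If $L$ is free over $A_e$ for some $e\in E_x$, it is $1-q$ times the graded rank.

\medskip
\noindent{\bf Step 1: one edge.} Let $(F,G,j)$ be a crossing of $e\colon x\to y$ for $X'$. It need not be a crossing for $X$. In each face $\Phi$ based at $x$ and containing $e$, it selects a side $(F\cap\Phi,G\cap\Phi,j_\Phi)$ for $X'$. Using these exponents and the characters $\pi_\Phi$ of $X$, set
$$\gamma=\prod_\Phi\pi_\Phi^{\,j_\Phi}\in A_e.$$
Since $G$ is a chamber at $y$ for $X'$, the induction hypothesis says that $M_y(G)$ is free of graded rank $P'^{\,G}_{y,w}$. By Lemma~\ref{edgefree} and \eqref{jsum}, the module $\gamma M_e(G)$ is free over $A_e$, of graded rank $q^jP'^{\,G}_{y,w}$. We claim that
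\begin{equation}
\label{inclusion}
\rho_e(M_x(F))\subseteq\gamma M_e(G).
\end{equation}
The right member is free and has the same rank as $M_e$. So it suffices to check the claim at each prime $\q$ of height one in $A_e$. We distinguish three cases.

(a) The prime $\q$ is not of the form $(\pi_\Phi)$. By Lemmas~\ref{transverse} and~\ref{edgefree}, we have $(\gamma M_e(G))_\q=(M_e)_\q$, and there is nothing to prove.

(b) We have $\q=(\pi_\Phi)$, and $\psi$ matches the sides in $\Phi$. Then $(F\cap\Phi,G\cap\Phi,j_\Phi)$ is a side for $X$ as well. At $\q$, the element $\gamma$ is a unit times $\pi_\Phi^{\,j_\Phi}$. So the two members of \eqref{inclusion} agree at $\q$, by Proposition~\ref{local}(2).

(c) We have $\q=(\pi_\Phi)$, and $\Phi$ is smooth for both varieties. By Proposition~\ref{local}(1) for $X'$, the triple $(F,G,j_\Phi)$ is balanced on $\Phi$. We conclude by Proposition~\ref{local}(2) for $X$.

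This proves \eqref{inclusion}. Together with \eqref{recursion} for $X'$, it gives
\begin{equation}
\label{inequality}
[M_x(F)]-[M_x(F\cup\{e\})]\le(1-q)\,q^jP'^{\,G}_{y,w}=P'^{\,F}_{x,w}-P'^{\,F\cup\{e\}}_{x,w}.
\end{equation}
Equality holds in \eqref{inequality} if and only if it holds in \eqref{inclusion}.

\medskip
\noindent{\bf Step 2: all edges.} Take any chamber at $x$ for $X'$, and include it in a sequence $F_0,\dots,F_m$ as in Lemma~\ref{gallery} for $X'$. Add the inequalities \eqref{inequality} for the $m$ crossings. Since $\emptyset$ and $E_x$ are chambers for both varieties, we obtain
$$P^{\emptyset}_{x,w}-P^{E_x}_{x,w}\le P'^{\,\emptyset}_{x,w}-P'^{\,E_x}_{x,w}\qquad(0<q<1).$$
The hypotheses and the statement $(*)$ are symmetric in $X$ and $X'$, so the opposite inequality also holds. Hence each of the $m$ inequalities is an equality. Moreover, by \eqref{ends},
$$P_{x,w}(q)-q^{c}P_{x,w}(q^{-1})=P'_{x,w}(q)-q^{c'}P'_{x,w}(q^{-1}),$$
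where $c$ and $c'$ are the codimensions of $x$ in $\overline w$ for the two varieties. By \eqref{degree}, the two members have degrees $c$ and $c'$, so $c=c'$. Comparing the terms of degree less than $c/2$, we get $P_{x,w}=P'_{x,w}$.

\medskip
\noindent{\bf Step 3: freeness.} We show by induction on $k$ that $M_x(F_k)$ is free of graded rank $P'^{\,F_k}_{x,w}$. The case $k=0$ has just been proved. Let $k>0$. Since \eqref{inclusion} is an equality for $e_k$, the module $M_x(F_k)$ is the kernel of a surjection from the free module $M_x(F_{k-1})$ onto a free $A_x/(\alpha_{e_k})$-module. The latter has projective dimension at most one over $A_x$, so the kernel is graded free. Its graded rank is given by the equality in \eqref{inequality}.

Together with Proposition~\ref{free} for $X'$, this proves $(*)$ for the chambers of $X'$. The chambers of $X$ are treated symmetrically.
\end{proof}

\section{Combinatorial Invariance}
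\label{last}

We close with the consequences of Theorem~\ref{main}. The first one is immediate.

\begin{cor}
\label{smooth}
Among admissible varieties with smooth faces, the polynomial $P_{u,v}$ depends only on the unlabeled orbit graph of $[u,v]$ and on the list of its faces.
\end{cor}

\subsection{Toric varieties}
A normal toric variety is admissible for $B=T$, with its usual transversal slices. The edges of its orbit graph are the covering relations. The weights at $x$ span the extreme rays of a pointed cone, so no three of them are coplanar. Hence a face is either an interval of length two, or a pair of edges leaving $x$ which lies in no such interval. All faces are smooth, since normal toric varieties of dimension at most two are rationally smooth. Corollary~\ref{smooth} thus gives the known fact that $P_{u,v}$ depends only on the poset $[u,v]$.

\subsection{Flag varieties and partial flag varieties}
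Let $(W,S)$ be the Weyl group of a Kac--Moody group, and let $H\subseteq S$. A Schubert variety in the corresponding partial flag variety is admissible for a finite-dimensional quotient of the Borel subgroup. The slices are its intersections with the opposite cells (see \cite{Kum,BM}). The vertices of the orbit graph are indexed by the minimal coset representatives $W^H$. There is an edge $x\to y$ if and only if $x<y$ and $yW_H=rxW_H$ for a reflection $r$. The polynomial $P_{u,v}$ is the parabolic polynomial $P^{H,-1}_{u,v}$, in the notation of \cite{Mar1} (see \cite{Deo,KT}).

The reflections whose roots lie in a plane spanned by two roots generate a dihedral group $D$ \cite{Dy1}. A face based at $x$ is the part of the $D$-orbit of $xW_H$ which can be reached from $x$ inside the Schubert variety.

All faces are smooth. To see this, let $\ell_D(z)=\dim z^K$ be the number of edges of the $D$-orbit ending at $z$. The graph of the $D$-orbit is either the Bruhat graph of $D$ or a complete graph on a chain. In both cases, for $z\le_\Phi w$, there are $\ell_D(w)-\ell_D(z)$ edges from $z$ to vertices $\le_\Phi w$. So exactly $\dim w^K$ invariant curves of $\overline{w^K}$ pass through the attractive fixed point $p_z$. They are smooth and have pairwise independent weights. By \cite[Theorem~1.4]{Bri}, such a point is rationally smooth as soon as a punctured neighborhood of it is. We conclude by descending induction on $z$.

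Hence Corollary~\ref{smooth} applies to all the polynomials $P^{H,-1}_{u,v}$. For $H=\emptyset$, we recover the crystallographic case of Theorem~\ref{cic}.

\begin{cor}
Isomorphic Bruhat intervals in Weyl groups of Kac--Moody groups have the same Kazhdan--Lusztig polynomial.
\end{cor}
\begin{proof}
A poset isomorphism $\psi$ preserves the directed Bruhat graph (\cite[Proposition~3.3]{Dy1}; see \cite[Section~3]{OAI} for infinite groups). We show that it preserves the faces.

The product of two distinct reflections determines the plane of their roots. Hence a complete bipartite subgraph whose parts both have at least two vertices lies in a single coset of a dihedral group $D$ as above. A face with more than three vertices is such a subgraph, so $\psi$ maps it into a face with the corresponding base. The same holds for $\psi^{-1}$, and therefore $\psi$ matches these faces. The remaining faces based at $x$ are the pairs of edges of $E_x$ which lie in none of the larger ones.
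\end{proof}

For $H\ne\emptyset$, the graph cannot be replaced by the poset, even for lower intervals.

\begin{exa}
\label{example}
Let $W$ be of type $A_4$, with Coxeter graph $b-a-t-r$. Let $H=\{b,t,r\}$ and $v=rtba$. Let $W'$ be of type $B_3$, with Coxeter graph $b-a-t$ and $m(a,t)=4$. Let $H'=\{b,t\}$ and $v'=atba$. The lower intervals of $v$ and $v'$ in the two quotients are
$$\{1,a,ba,ta,tba,rta,v\}\qquad\text{and}\qquad\{1,a,ba,ta,tba,ata,v'\},$$
and matching the elements in this order is a poset isomorphism. Deodhar's recursion gives $R^{H,-1}_{a,v}=q(q-1)^2$ and $R^{H',-1}_{a,v'}=q^2(q-1)$. In both cases, the defining identity of the polynomial $P$ indexed by $a$ and the top element reads
$$q^3P(q^{-1})-P(q)=2(q-1)+(q-1)^2+q(q-1)+R(q).$$
Hence $P^{H,-1}_{a,v}=1$, while $P^{H',-1}_{a,v'}=1+q$. The orbit graphs differ: only the second has an edge from $a$ to the top element.
\end{exa}

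\subsection{Horospherical varieties}
Our last family contains both affine toric varieties and cones over flag varieties. Let $\mathbf G$ be a connected reductive group, with Borel subgroup $\mathbf B$ and maximal torus $\mathbf T$. Let $\mathcal C$ be a rational polyhedral cone of dominant weights, and let $\lambda_1,\dots,\lambda_n$ generate the monoid of characters in $\mathcal C$. Let $v_i$ be a highest weight vector of the simple module $V(\lambda_i)$. Set
$$X_{\mathcal C}=\overline{\mathbf G\cdot(v_1+\dots+v_n)}\subseteq V(\lambda_1)\oplus\dots\oplus V(\lambda_n).$$
The group $B=\mathbf B\times\mathbf T$ acts on $X_{\mathcal C}$, the second factor acting on $V(\lambda_i)$ by the scalar $\lambda_i$. Its orbits are the $\mathbf B$-orbits.

\begin{cor}
The variety $X_{\mathcal C}$ is admissible. Hence the local intersection cohomology of its Borel orbit closures is computed by \eqref{recursion} and is invariant under combinatorial equivalence.
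\end{cor}
\begin{proof}
By \cite{VP}, the $\mathbf G$-orbits are those of the vectors $v_\tau=\sum_{\lambda_i\in\tau}v_i$, where $\tau$ is a face of the cone $\mathcal C$. The orbit $\mathbf Gv_\tau$ is a torus bundle over a partial flag variety $\mathbf G/\mathbf P_\tau$. So each $B$-orbit $x$ contains a point $p_x=\dot wv_\tau$, with $w$ in the Weyl group.

Let $\tau^\perp$ be the subtorus of the second factor on which the characters in $\tau$ are trivial. The stabilizer of $p_x$ is an extension of $\mathbf B\cap w\mathbf P_\tau w^{-1}$ by $\tau^\perp$, and $T_x$ is an extension of $\mathbf T$ by $\tau^\perp$. This gives A1.

Forgetting the coordinates with $\lambda_i\notin\tau$ defines an equivariant retraction of an open subset of $X_{\mathcal C}$ onto $\mathbf Gv_\tau$. Let $\mathbf U^-$ be the opposite maximal unipotent subgroup, and let $N_x$ be the preimage of $\mathbf U^-p_x$ under the retraction. It is a slice at $p_x$, because $\mathbf U^-p_x$ is a slice inside $\mathbf Gv_\tau$. To contract it, lift a strictly antidominant cocharacter of $\mathbf T$ to $T_x$, and add a large multiple of a cocharacter of $\tau^\perp$ which is positive on $\mathcal C\setminus\tau$. This gives A2.

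Let $z\in N_x\cap\mathbf Gv_\sigma$, with image $\bar z$ in $\mathbf G/\mathbf P_\sigma$. Then $\dim T_xz\ge\dim\sigma-\dim\tau+\dim\mathbf T\bar z$. So the invariant curves in $N_x$ are of two kinds. For $\sigma=\tau$, they are the root curves in $\mathbf U^-p_x$; their weights are distinct negative roots and are trivial on $\tau^\perp$. For $\sigma$ covering $\tau$, there is one curve for each fixed point $w'\mathbf P_\sigma$ over $w\mathbf P_\tau$. Its weight is proportional to the restriction of $(w'\lambda,\lambda)$, for $\lambda$ in the relative interior of $\sigma$. The restriction of this weight to $\tau^\perp$ is nonzero, and its direction determines $\sigma$. For a given $\sigma$, different fixed points give different characters $w'\lambda$. Hence the weights are pairwise nonproportional, and A3 holds.
\end{proof}

\end{document}
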